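\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\bar{\mathbb{E}}}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\tT}{\widetilde T}
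\newcommand{\wick}[1]{{:}#1{:}}

\title{The two-dimensional quantum Ising-Kac model converges to $\Phi^4_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the transverse-field Ising model on the square lattice with a positive definite Kac interaction of range $\ga^{-1}$. For transverse fields in a window of width $\ga^4$, we prove that the rescaled magnetisation in imaginary time converges to the $\Phi^4_3$ measure as $\ga\to0$. The rate is polynomial, and it is uniform in the volume throughout the symmetric phase. Consequently, infinite-volume ground states of this spin-$\frac12$ system converge to the vacuum of the relativistic $\varphi^4$ theory in $2+1$ dimensions. We locate the window, including a logarithmic term, and deduce an upper bound on the critical transverse field.
\end{abstract}

\section{Introduction}

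We consider quantum spins on a two-dimensional periodic lattice, with Hamiltonian
\begin{equation}\label{eq:H}
H=-\frac12\sum_{i,j}K_\ga(i-j)\,\sigma^z_i\sigma^z_j-h\sum_j\sigma^x_j-\eta\sum_j\sigma^z_j .
\end{equation}
Here $K_\ga\ge0$ has total mass one and range of order $\ga^{-1}$. The longitudinal field $\eta$ will be zero or very small. Mean-field theory places the quantum phase transition at $h=1$. We show that for
\begin{equation}\label{eq:window}
h=1-\fa\ga^2+\frac{3}{4\pi^2}\,\ga^4\log\frac1\ga+O(\ga^4),
\end{equation}
with an explicit $\fa>0$, the magnetisation converges after rescaling to the $\Phi^4_3$ field. The law of this field is formally proportional to
\[
\exp\Bigl(-\int\tfrac12|\nabla\Phi|^2+\tfrac12(\mu-\infty)\Phi^2+\tfrac14\Phi^4\Bigr)\,d\Phi ,
\]
and one of its three coordinates is the imaginary time of the spin system.

It is a basic prediction of the theory of quantum phase transitions that the transverse-field Ising model in $d$ dimensions is described, near its critical point, by the relativistic $\varphi^4$ theory in $d+1$ dimensions \cite{Her76,Sac11}. A Kac interaction turns this prediction into a precise question, because the limit should be the super-renormalisable theory constructed in \cite{FO76}. The model has been analysed rigorously on the complete graph \cite{CCIL08}, and its phase transition is sharp for every finite range \cite{CI10}. We know of no earlier result on its Kac scaling limit.

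More is known for classical spins. Simon and Griffiths \cite{SG73} obtained lattice $\varphi^4$ models from mean-field blocks of Ising spins, with the continuum limit taken afterwards. The Glauber dynamics of the classical Ising-Kac model converges to the dynamical $\Phi^4_d$ model for $d=1$ \cite{BPRS93,FR95}, $d=2$ \cite{MW17} and $d=3$ \cite{GMW23}. For $d=2$ the Gibbs measures converge too \cite{HI18}. On the quantum side, the closest results derive the complex $\Phi^4_3$ measure from a three-dimensional Bose gas \cite{NZZ25,Lia26}. That limit is semiclassical, and imaginary time does not survive in it. The results of \cite{MW17,GMW23,HI18,NZZ25} concern a torus of fixed macroscopic size.

There are two new difficulties for \eqref{eq:H}. The first is that the interaction does not average over time. The time derivative in the limiting action has to come from the flips of individual spins, and the effective non-linearity is neither polynomial nor local in time. The second is that a ground state lives on an infinite time axis, so the estimates must not deteriorate with the volume.

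In this article we compare the spin system directly with the nearest-neighbour lattice approximation of $\Phi^4_3$. Let $\fe\approx\ga^2$ be the rescaled range of the interaction. In each model we observe the Fourier modes below $\La=\fe^{-5/9}$, with a small Gaussian error. Since $\La^2$ exceeds the mass counterterm, the field is log-concave conditionally on this observation. Two Picard iterations of its Langevin equation then determine the score (the gradient of the log-density) of the observation, up to an error which vanishes per unit volume. The scores of the two models agree because $\fe^2\La^{7/2}\to0$. The logarithmic Sobolev inequality of Bauerschmidt and Dagallier \cite{BD24}, which we need only for the lattice model, turns this into a coupling.

Conditioning on a Gaussian observation is the idea behind the Polchinski flow and stochastic localisation \cite{BBD24}. The expansion around a linear equation goes back to \cite{DD03}, and our continuity argument for the a priori bound is in the spirit of \cite{BFS83}.

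\subsection{Structure of the article}

Section~\ref{sec:model} contains the model and the main results. In Section~\ref{sec:phi4} we collect the facts on $\Phi^4_3$ that we use. Section~\ref{sec:actions} places both models in one class of actions, for which we compute the score in Section~\ref{sec:score}. The main results are proved in Section~\ref{sec:proof}. Estimates on kernels are in Appendix~\ref{sec:kernels}.

\subsection{Notation}

We write $\T$ for a product of three circles of length $L\ge1$, some of which may be replaced by grids. Integrals along a grid are Riemann sums, and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\T)$. Frequencies $k=(k_0,k_1,k_2)$ belong to $\frac{2\pi}{L}\Z^3$, restricted to the Brillouin zone in the grid directions, and $\int_k:=L^{-3}\sum_k$. We identify Fourier multipliers with their symbols. For a small parameter $\fe$ we set $|k|_\fe=|k|\wedge\fe^{-1}$ and $\La=\fe^{-5/9}$, so that
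\begin{equation}\label{eq:exponents}
\La^2\gg\fe^{-1},\qquad \fe^2\La^{7/2}=\fe^{-1/2}\La^{-1}=\fe^{1/18},\qquad \fe\La^{3/2}+\La^{-1/2}\ll\fe^{1/18}.
\end{equation}

For a random field on $\T$ let $\|f\|_p^p=L^{-3}\int_\T\E|f|^p$. We write $f=\CO(a)$ if $\|f\|_p\le C_{p,\kappa}\fe^{-\kappa}a$ for all $p<\infty$ and $\kappa>0$, and $f=\CO^{(2)}(a)$ if this holds for $p=2$. These constants, and those implicit in $\lesssim$ and $O(\cdot)$, never depend on $\fe$ or $L$.

A symbol $m$, defined for real $k$, is \emph{of type} $w(k)$ on a region if there
\[
|\partial^\alpha m(k)|\lesssim w(k)\prod_{i=0}^2(|k_i|+|k|_\fe)^{-\alpha_i},\qquad\alpha\in\{0,1\}^3 .
\]
By the Marcinkiewicz multiplier theorem and transference \cite{Gra14}, a symbol which is of type $1$ on a rectangle and zero elsewhere is bounded for $\|\cdot\|_p$, $1<p<\infty$, uniformly in $\T$. We use this without further mention. For trigonometric polynomials with frequencies $O(\La)$, the norms on a grid of mesh at most $\fe$ and on the continuous torus are equivalent.

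\section{The quantum Ising-Kac model}\label{sec:model}

Fix a smooth, compactly supported, radial function $\fK:\R^2\to[0,\infty)$ with
\[
\widehat\fK\ge0,\qquad\int\fK=1,\qquad\int|x|^2\fK(x)\,dx=4 .
\]
Let $K_\ga(j)$ be proportional to $\fK(\ga j)$, with $\sum_{j\in\Z^2}K_\ga(j)=1$. We consider \eqref{eq:H} on $(\Z/N\Z)^2$ at inverse temperature $\beta$.

The imaginary-time correlations of the operators $\sigma^z_j$ are the moments of a law on paths $\sigma_j:\R/\beta\Z\to\{\pm1\}$. To define it, take independent spins which flip at rate $h$, condition them to be periodic, and tilt by
\[
\exp\int_0^\beta\Bigl(\frac12\sum_{i,j}K_\ga(i-j)\sigma_i(t)\sigma_j(t)+\eta\sum_j\sigma_j(t)\Bigr)dt .
\]

This law is a limit of classical Ising ferromagnets, by the Trotter formula, and so are the lattice $\varphi^4$ measures \cite{SG73}. We use three inequalities for such limits. For $\eta\ge0$, correlations are non-negative (Griffiths). For $\eta\ge0$, a linear combination $F$ of spins with non-negative coefficients satisfies
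\begin{equation}\label{eq:Newman}
\E F^{2n}\le(2n-1)!!\,(\E F^2)^n ;
\end{equation}
this is \cite{New75}, applied with a ghost spin. Finally, the covariance of two spins in an arbitrary external field lies between zero and its value in zero field \cite[Cor.~1.3]{DSS23}.

\subsection{Convergence of a rescaled model}

Given $L\ge1$, we set
\begin{equation}\label{eq:scaling}
N=\lfloor L\ga^{-3}\rfloor,\qquad\eps=L/N,\qquad\fe=\eps^{2/3},\qquad\delta=\sqrt2\,\fe,\qquad\beta=\frac{L}{2h\fe}.
\end{equation}
Thus $\fe=\ga^2(1+O(\ga^3/L))$. The rescaled magnetisation is the field
\[
X_\ga(x_0,\eps j)=\delta^{-1}\sigma_j\Bigl(\frac{x_0}{2h\fe}\Bigr)\qquad\text{on }\ \T=(\R/L\Z)\times(\eps\Z/L\Z)^2 .
\]
For $f=(f_1,\dots,f_r)$ with $f_i\in C_c^\infty(\R^3)$, let $d_f(X,X')$ be the $2$-Wasserstein distance between the laws of the vectors $(\langle X,f_i\rangle)_i$ and $(\langle X',f_i\rangle)_i$. On a torus the test functions are periodised.

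The $\Phi^4_3$ field $\Phi_{\mu,L}$ on the torus of side $L$, the susceptibility $\chi^{a,L}(\mu)$ of its lattice approximation with mesh $a$, and the critical mass $\mu_c$ are recalled in Section~\ref{sec:phi4}. Our constants depend on $L$ only through the numbers $\bar\chi$ and $a_0$ in the bound
\begin{equation}\label{eq:chi}
\chi^{a,L}(\mu)\le\bar\chi\qquad\text{for all }\ a=2^{-m}L\le a_0 .
\end{equation}
Such a bound holds for every fixed $\mu$ and $L$. If $\mu>\mu_c$, it holds uniformly over large $L\in2^{\mathbb N}$.

\begin{theorem}\label{thm:main}
There are numbers $h_{\ga,L}$ with the following property. Let $\mu\in\R$ and $L\ge1$ satisfy \eqref{eq:chi}, and fix $f$. Then there are $\ga_0,C>0$, depending only on $\fK,\mu,\bar\chi,a_0$ and $f$, such that
\[
d_f(X_\ga,\Phi_{\mu,L})\le C\ga^{1/10}
\]
whenever $\ga\le\ga_0$, $|h-h_{\ga,L}-\mu\ga^4|\le\ga^5$ and $0\le\eta\le\ga^{10}$.

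Furthermore, $h_{\ga,L}$ has a limit $h_\ga$ as $L\to\infty$. It satisfies \eqref{eq:window} uniformly in $L$, with
\begin{equation}\label{eq:a}
\fa=\int_{\R^2}\frac{(1-E(p))(3+E(p))}{2E(p)}\,\frac{dp}{(2\pi)^2},\qquad E(p)=\bigl(1-\widehat\fK(p)\bigr)^{1/2}.
\end{equation}
\end{theorem}

When $L\to\infty$ at fixed $\ga$, both $N$ and $\beta$ diverge. Every limit point of the thermal states is therefore a ground state on $\Z^2$.

\begin{corollary}\label{cor:ground}
Let $\mu>\mu_c$, $h=h_\ga+\mu\ga^4$ and $\eta=0$. Let $X_\ga^\infty$ be any limit point in law of $X_\ga$ as $L\to\infty$ in $2^{\mathbb N}$. As $\ga\to0$, the finite-dimensional distributions of $X^\infty_\ga$, and all their moments, converge to those of the $\Phi^4_3$ measure on $\R^3$ with mass $\mu$.
\end{corollary}

Let $m_\ga(h)$ be the spontaneous magnetisation, that is, minus the right derivative at $\eta=0$ of the ground state energy per site in infinite volume. The critical field is $h_c(\ga)=\sup\{h:m_\ga(h)>0\}$.

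\begin{corollary}\label{cor:critical}
One has $h_c(\ga)\le h_\ga+(\mu_c+o(1))\ga^4$ as $\ga\to0$.
\end{corollary}

\begin{remark}
We do not prove the matching lower bound on $h_c(\ga)$. For $\mu\le\mu_c$ we obtain convergence on every torus, but no estimate which is uniform in $L$. The assumption $\widehat\fK\ge0$ is needed for the auxiliary field below. It holds whenever $\fK$ is a convolution square.
\end{remark}

\subsection{An auxiliary field}

Let $\widehat K(k)=\sum_jK_\ga(j)e^{-i\eps(k_1,k_2)\cdot j}$. By \eqref{eq:scaling}, the interaction gives the paths the weight $\exp(\langle X_\ga,\widehat KX_\ga\rangle/2h\fe^2)$. To work in finite dimensions, we replace $\widehat K$ in this weight by
\[
\fm(k)=\widehat K(k)\,\widehat\varrho(k_0/n),\qquad n\ge\fe^{-2},
\]
where $\varrho$ is an even probability density on $\R$ and $\widehat\varrho\ge0$ is smooth with compact support. The model remains ferromagnetic, and it converges to the original one in total variation as $n\to\infty$. All our estimates are uniform in $n$, so we keep the name $X_\ga$.

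Let $\mathcal H$ be the space of real functions on $\T$ with frequencies in $\{\fm>0\}$. Given $X_\ga$, let $u\in\mathcal H$ be Gaussian with
\begin{equation}\label{eq:u-given-X}
\text{mean }\ h^{-1}\fm X_\ga\qquad\text{and covariance }\ h^{-1}\fe^2\fm .
\end{equation}
Integrating out the spins shows that $u$ has a density $e^{-S}$ with
\begin{equation}\label{eq:gradS}
\fm\nabla S(u)=\fe^{-2}\bigl(hu-\delta^{-1}\fm\,\mathsf m[\phi]\bigr),\qquad\phi=\frac{\delta u}2+\frac{\eta}{2h}.
\end{equation}
The map $\mathsf m$ acts on each time line separately, in the variable $\tau=x_0/\fe\in\R/\ell\Z$, where $\ell=L/\fe$. It is the mean of one periodic spin path $\sigma(\tau)$ with flip rate $\frac12$, tilted by $\exp\int\phi\sigma\,d\tau$. Set
\begin{equation}\label{eq:T}
T_\pm=(1\pm\partial_\tau)^{-1}=(1\pm i\fe k_0)^{-1},\qquad T_0=T_+T_-=\tfrac12(T_++T_-).
\end{equation}

\begin{lemma}\label{lem:spin}
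For continuous $\phi$, the derivative $\mathsf C=D\mathsf m[\phi]$ has a kernel between $0$ and that of $2T_0$, and $\mathsf C\le1+T_0$ as a quadratic form. Moreover, $|\mathsf m[\phi]-\tanh(a_++a_-)|\le2e^{-\ell}$, where $a_\pm$ are the periodic solutions of
\begin{equation}\label{eq:cavity}
\pm a_\pm'=\phi-\tfrac12\sinh2a_\pm .
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $\mathsf C$ is the covariance of $\sigma$. In zero field it equals $\cosh(\ell/2-|\tau-\tau'|)/\cosh(\ell/2)$, which is at most the kernel $\chi$ of $2T_0$. Hence $0\le\mathsf C\le\chi$ pointwise, by \cite{DSS23}. Writing $g=g(\tau)$ and $\bar g=g(\tau')$, we get
\begin{align*}
\int g\,(2-\mathsf C)g&=\frac12\iint\Bigl((\chi-\mathsf C)(g^2+\bar g^2)+\mathsf C\,(g-\bar g)^2\Bigr)\\
&\ge\frac14\iint\chi\,(g-\bar g)^2=\int g\,(1-T_0)g .
\end{align*}

Next, the monodromy matrix of $\psi'=(\phi\sigma^z+\frac12\sigma^x)\psi$, based at $\tau$, has positive entries and determinant one. Its right and left Perron vectors are proportional to $(e^{a_\pm},e^{-a_\pm})$, where $a_\pm$ solve \eqref{eq:cavity}. Its Perron eigenvalue is $e^\lambda$ with $\lambda=\frac12\int\cosh2a_+\ge\ell/2$. Since $\sigma^z$ is traceless, $\mathsf m[\phi]=\tanh(a_++a_-)\tanh\lambda$.
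\end{proof}

\section{The $\Phi^4_3$ model}\label{sec:phi4}

Let $a=2^{-m}L$, and let $C_M$ be the kernel of $(-\Delta_a+M)^{-1}$ on $(a\Z/L\Z)^3$, where $\Delta_a$ is the nearest-neighbour Laplacian. The lattice measure $\nu^{a,L}_\mu$ has the action
\begin{equation}\label{eq:lattice}
\int\frac12\varphi(-\Delta_a\varphi)+\frac14\varphi^4+\frac12\Bigl(\mu-3C_1(0)+6\int C_1^3\Bigr)\varphi^2 .
\end{equation}
Its susceptibility $\chi^{a,L}(\mu)=\int\E[\varphi(0)\varphi(x)]\,dx$ is non-increasing in $\mu$, and it is bounded in $a$ for fixed $L$; see \cite[Sec.~1]{BD24}. The field $\Phi_{\mu,L}$ is the limit in law of $\varphi$ as $a\to0$ \cite{Par75,HM18}.

\begin{theorem}\label{thm:LSI}
Assume \eqref{eq:chi}. For $a\le a_0$ and $\mu'\ge\mu$, the measure $\nu^{a,L}_{\mu'}$ satisfies a logarithmic Sobolev inequality for the $L^2$ gradient, with a constant depending only on $\mu$ and $\bar\chi$. The symbol of its covariance is at most $\bar\chi\wedge C|k|^{-2}$.
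\end{theorem}

The first statement is \cite[Thm.~1.1]{BD24} for $\mu'=\mu$. The bound proved there is an increasing function of the susceptibilities at masses above $\mu$, so it also applies to $\mu'\ge\mu$; see \cite[Thm.~2.6]{BD24} and \cite[Sec.~1.3]{PW26}. The second statement combines the Griffiths inequalities with the infrared bound \cite{FSS76}.

The critical mass $\mu_c\in\R$ is the infimum of the masses at which the susceptibility is bounded uniformly in the volume and in small meshes. For $\mu>\mu_c$, Peroni and Weber \cite[Thm.~1.1]{PW26} prove that $\nu^{a,L}_{\mu+\delta_L}$ converges weakly as $a\to0$ and $L\to\infty$ along powers of two. The shift $\delta_L=O(e^{-cL})$ comes from their choice of counterterm. The limit is the $\Phi^4_3$ measure on $\R^3$. They show that it is Euclidean invariant and that the associated quantum field theory has a mass gap.

\section{A class of actions}\label{sec:actions}

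From now on all grids have mesh at most $\fe$. Either $T_\pm$ and $T_0$ are given by \eqref{eq:T}, or they all equal $1$. The indices $j,l$ run over $\{0,+,-\}$, and
\[
c_0=\tfrac23,\qquad c_\pm=\tfrac16,\qquad\tT_0=1,\qquad\tT_\pm=T_\pm .
\]
Note that $\sum_jc_j=1$. We write $H_n(\cdot\,;s)$ for the Hermite polynomials of variance $s$, so $H_3(x;s)=x^3-3sx$.

\begin{definition}\label{def:admissible}
Let $1\le M\lesssim\fe^{-1}$ and $Q(k)=|k|^2+M$. A smooth action $S$ is \emph{admissible with parameter} $M$ if there are smooth, real, even symbols $\fm$ and $A$, periodic in the grid directions, with the following properties. The domain $\mathcal H$ of $S$ consists of the functions with frequencies in $\{\fm>0\}$ and is finite-dimensional.
\begin{enumerate}
\item[(A1)] One has $0\le\fm\le1$ and $\int_kT_0\fm\lesssim\fe^{-3}$, and $\fm-1$ is of type $\fe^2|k|_\fe^2$. The symbol $A$ is of type $|k|_\fe^2+M$, and $A\gtrsim|k|_\fe^2+M$. For $|k|\le\fe^{-1}$, the difference $A-Q$ is of type $(\fe+\fe^2|k|^2)Q$.
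\item[(A2)] $\operatorname{Hess}S\ge\fm^{-1}(c|k|_\fe^2-C\fe^{-1})$ everywhere.
\item[(A3)] $\fm\nabla S(u)=Au+\fm\mathcal N(u)$, where
\[
\mathcal N(u)=\sum_jc_j\tT_jH_3(T_ju;s_j)+Bu+\fe^2V(u)+R(u),\qquad s_j=\int_k|T_j|^2\frac{\fm}{A}.
\]
Here $B=b_1T_0+b_2T_0^2$ with $|b_1|+|b_2|\lesssim\La$. The map $V$ is a fixed homogeneous expression of degree five, built from the $T_ju$ by products, linear combinations and further applications of the $T_j$. Finally, $R(Z+g)=\CO(\fe^{1/2})$ whenever $g=\CO(\fe^{-1/2})$ and $Z$ is a centred stationary Gaussian field with covariance at most $\fm/A$.
\end{enumerate}
\end{definition}

For $n=1,2$ and a positive symbol $A'$ we define the loop sums
\begin{equation}\label{eq:Gamma}
\Gamma^{(n)}_{jl}[A'](k)=\int_{q_1}\!\!\cdots\!\int_{q_n}\frac{(T_j\tT_l\fm)(p)\prod_i(T_j\overline{T_l}\,\fm/A')(q_i)}{A'(p)+\sum_iA'(q_i)},\qquad p=k-\sum_iq_i .
\end{equation}
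Let $Z^\circ$ be centred Gaussian with covariance $\fm/A$. The \emph{renormalised mass} of $S$ is
\begin{equation}\label{eq:mass}
\mu(S)=M+B(0)-\fs+\fq,
\end{equation}
where
\[
\fs=18\sum_{j,l}c_jc_l\,\Gamma^{(2)}_{jl}[A](0),\qquad\fq=\fe^2\,\E\bigl[DV(Z^\circ)1\bigr].
\]
Since $s_j\lesssim\fe^{-1}$, we have $|\fq|\lesssim1$. By Lemma~\ref{lem:loops}, $|\fs|\lesssim\log\fe^{-1}$.

\subsection{The lattice action}

Take a grid of mesh $a\in[\fe/2,\fe]$ in all directions. Set $\fm=T_j=1$, $A=-\Delta_a+M$ and $V=R=0$, and let $B=O(\La)$ be a constant. This gives an admissible action, which we call a \emph{lattice action}. Symmetrising \eqref{eq:Gamma} shows that $\fs=6\int C_M^3$. The corresponding measure is therefore $\nu^{a,L}_{\mu'}$, with
\begin{equation}\label{eq:lattice-mass}
\mu'=\mu(S)+3\bigl(C_1(0)-C_M(0)\bigr)-6\int(C_1^3-C_M^3)\ \ge\ \mu(S)-C\log\fe^{-1}.
\end{equation}
In particular $\mu'=\mu(S)$ when $M=1$.

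\subsection{The Ising-Kac action}

Write $h=1-\fe^2\fc$, and let $S_\fc$ be the action in \eqref{eq:gradS}. Set
\[
A^\circ=\fe^{-2}(1-\fm T_0)+1,\qquad s_j^\circ=\int_k|T_j|^2\frac{\fm}{A^\circ},\qquad D^\circ=3\sum_jc_js_j^\circ\,\tT_jT_j,\qquad d=D^\circ(0).
\]
By Lemma~\ref{lem:kernel}, $s_j^\circ\lesssim\fe^{-1}$.

\begin{lemma}\label{lem:admissible}
Let $|\fc|\lesssim\fe^{-1}$, $M\ge1$, $|d-\fc-M|\lesssim\La$ and $0\le\eta\le\ga^{10}$. Then $S_\fc$ is admissible with parameter $M$, and
\begin{equation}\label{eq:mass-Kac}
\mu(S_\fc)=3\sum_jc_js_j-\fs+\fq-\fc,\qquad|s_j-s_j^\circ|\lesssim\sqrt M .
\end{equation}
\end{lemma}

\begin{proof}
We take
\begin{equation}\label{eq:A}
A=\fe^{-2}h(1-\fm T_0)+\fm(D^\circ-dT_0)+M\fm T_0 .
\end{equation}
The symbol $D^\circ-dT_0$ is of type $\fe|k|_\fe^2$, so (A1) follows from Lemma~\ref{lem:kernel}. Also $|A-A^\circ|\lesssim M+\fe|k|_\fe^2$, which gives the bound on $s_j-s_j^\circ$. Lemma~\ref{lem:spin} and $\fm\le1$ yield
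\begin{equation}\label{eq:Hess}
\operatorname{Hess}S_\fc\ge\fe^{-2}\Bigl(\frac h\fm-\frac{1+T_0}2\Bigr)\ge\fm^{-1}\Bigl(\frac{1-\fm T_0}{2\fe^2}-\fc\Bigr),
\end{equation}
and (A2) follows.

We turn to (A3). By Lemma~\ref{lem:spin}, the field $\eta$ contributes $O(\fe^{-2}\delta^{-1}\eta)=O(\fe^2)$ to $\mathcal N$. We include this in $R$ and take $\phi=\delta u/2$. Let $s(a)=\frac12\sinh2a-a=\frac23a^3+\frac2{15}a^5+\cdots$. Then \eqref{eq:cavity} reads $a_\pm=T_\pm\phi-T_\pm s(a_\pm)$. Iterating this formula and expanding $\tanh$ gives
\begin{equation}\label{eq:expansion}
\mathsf m[\phi]=2T_0\phi-\frac13(2T_0\phi)^3-\frac23\sum_\pm T_\pm(T_\pm\phi)^3+\mathsf m_5[\phi]+\mathsf r[\phi],
\end{equation}
where $\mathsf m_5$ collects the terms of degree five and $\mathsf r$ is the remainder. Insert \eqref{eq:expansion} in \eqref{eq:gradS} and use $\delta^2=2\fe^2$. We obtain the formula in (A3), with $R=-\fe^{-2}\delta^{-1}\mathsf r$ and
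\[
B=3\sum_jc_j(s_j-s_j^\circ)\tT_jT_j+(d-\fc-M)T_0 .
\]
This has the required form, because $T_+^2+T_-^2=4T_0^2-2T_0$. It also gives \eqref{eq:mass-Kac}.

It remains to show that $\mathsf r=\CO(\fe^{7/2})$ when $u=Z+g$ is as in (A3). On each time line let
\[
\alpha(\tau)=\sup_{\tau'\in\R}e^{-|\tau-\tau'|/8}\max_\pm|T_\pm\phi(\tau')| .
\]
The Gaussian fields $\fe^{1/2}T_\pm Z$ have bounded variance, and their increments have variance $O(|\tau-\tau'|)$. The supremum of $|T_\pm g|$ over a unit interval is at most a constant times the value of $T_\pm|g|$ at an endpoint. Kolmogorov's criterion and a sum over unit intervals therefore give $\alpha=\CO(\fe^{1/2})$.

The function $\zeta=a_+-T_+\phi$ solves $\zeta'=-\zeta-s(T_+\phi+\zeta)$. Hence $|\zeta|'\le-|\zeta|$ whenever $|\zeta|>|T_+\phi|$, and so $|\zeta|\le\alpha$. The same argument applies to $a_-$, and we get $|a_\pm|\le2\alpha$.

Suppose that $\alpha\le1$ on $[\tau-\fe^{-1},\tau+\fe^{-1}]$. Then Taylor's formula for $s(a_\pm)$ holds on this interval with uniform constants. We carry out the iteration above with Duhamel's formula started at the endpoints. Since $\alpha(\tau')^7\le e^{7|\tau-\tau'|/8}\alpha(\tau)^7$, this gives $|\mathsf r(\tau)|\lesssim\alpha(\tau)^7+e^{-c/\fe}$. For a uniformly chosen point of $\T$, the supposition fails with probability smaller than any power of $\fe$. On that event we use $|\mathsf m|\le1$, and we bound the polynomial terms in \eqref{eq:expansion} by powers of $\alpha$.
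\end{proof}

\subsection{The renormalisation constant}\label{sec:constant}

Let $\fc_L$ be the limit as $n\to\infty$ of $3\sum_jc_js_j-\fs+\fq$, computed with $M=1$ and $\fc=d$ in \eqref{eq:A}. We define
\[
h_{\ga,L}=1-\fe^2\fc_L .
\]
By Wick's theorem, all terms are Fourier sums, and for fixed $\ga$ they are dominated uniformly in $n$ and $L$. Hence the limit in $n$ exists, and the Riemann sums converge as $L\to\infty$.

\begin{lemma}\label{lem:constant}
The number $h_{\ga,L}$ satisfies \eqref{eq:window} uniformly in $L$. If $M=1$, $|\fc-d|\lesssim\La$ and $n$ is large enough, then
\begin{equation}\label{eq:mass-linear}
\mu(S_\fc)=\fc_L-\fc+O(\fe\La).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:mass-Kac} and Lemma~\ref{lem:loops}, $\fc_L=d-\frac3{8\pi^2}\log\fe^{-1}+O(1)$, where $d=\int_k(2T_0^2+T_0)\fm/A^\circ$. The second derivatives of this summand have integral $O(1)$, so the sum differs from the corresponding integral by $O(1)$. Dropping the term $1$ from $A^\circ$ and replacing $\fm$ by $\widehat\fK(\fe k_1,\fe k_2)$ cost $O(1)$ as well. Therefore
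\[
d=\frac1\fe\int\Bigl(1+\frac2{1+\omega^2}\Bigr)\frac{1-E(p)^2}{\omega^2+E(p)^2}\,\frac{d\omega\,dp}{(2\pi)^3}+O(1)=\frac\fa\fe+O(1),
\]
which proves the first claim.

Replacing $\fc$ by $d$ in \eqref{eq:A} multiplies $A$ by $1+O(\fe^2\La)$. By Wick's theorem, this changes $s_j$, $\fs$ and $\fq$ by $O(\fe\La)$. Now \eqref{eq:mass-linear} follows from \eqref{eq:mass-Kac}.
\end{proof}

\section{The score of the low modes}\label{sec:score}

Let $P$ be the projection on the frequencies $|k|_\infty\le\La$. We regard its range $\mathcal E$ as a space of trigonometric polynomials on the continuous torus, so that $\mathcal E$ is the same for all admissible actions. For $|k|\lesssim\La$ set $\rho=(A/\fm Q)^{1/2}$. By (A1), $\rho-1$ is of type $\fe+\fe^2|k|^2\lesssim\fe^2\La^2$ there.

Let $u$ have density $e^{-S}$, and let $\xi$ be an independent standard Gaussian vector in $\mathcal E\subset L^2$. We denote by $p_S$ the density of the \emph{observation}
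\begin{equation}\label{eq:observation}
\rho Pu+\La^{-1}\xi .
\end{equation}
The factor $\rho$ makes the quadratic part of $\log p_S$ exactly the same for all models.

\begin{proposition}\label{prop:score}
There are maps $\mathbf s_{M,\mu}:\mathcal E\to\mathcal E$, depending only on $M,\mu,L$ and $\fe$, with the following property. Let $S$ be admissible with parameter $M$, and let $|\mu(S)-\mu|\lesssim\fe\La$. Then every random $Y\in\mathcal E$ with $Y=\CO(\La^{1/2})$ satisfies
\[
\nabla\log p_S(Y)=\mathbf s_{M,\mu}(Y)+\CO^{(2)}(\fe^{1/18}).
\]
\end{proposition}

It is important that $Y$ need not have the law $p_S$. The proof takes the rest of this section.

\subsection{The conditional measure}

Set
\[
A_*=Q+\La^2P,\qquad G_*=1/A_*,\qquad A_\La=AA_*/Q,\qquad G=\fm/A_\La ,
\]
and let $y_*=\La^2G_*Y$ and $y=\rho^{-1}y_*$. Then $G=\rho^{-2}G_*$ for $|k|\lesssim\La$, and $y=\CO(\La^{1/2})$.

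Given that the observation equals $Y$, the field $u$ has the action $S_Y(u)=S(u)+\frac12\La^2\|Y-\rho Pu\|^2_{L^2}$. By (A2), (A3) and \eqref{eq:exponents},
\begin{equation}\label{eq:SY}
\fm\nabla S_Y(u)=A_\La(u-y)+\fm\mathcal N(u),\qquad\operatorname{Hess}S_Y\ge c\,\fm^{-1}\Omega^2,\qquad\Omega=|k|_\fe+\La .
\end{equation}
Let $W$ be a two-sided Brownian motion in $\mathcal H$. Let $U_0$ have density $e^{-S_Y}$ given $Y$, with $(Y,U_0)$ independent of $W$. We consider
\[
dU=-\fm\nabla S_Y(U)\,dt+\sqrt{2\fm}\,dW,\qquad dZ=-A_\La Z\,dt+\sqrt{2\fm}\,dW,
\]
where $Z$ is the stationary solution, which has covariance $G$. Write $\Eb$ for the expectation given $Y$. The process $U$ is stationary given $Y$, and differentiating the Gaussian convolution in \eqref{eq:observation} gives
\begin{equation}\label{eq:Tweedie}
\nabla\log p_S(Y)=\La^2\bigl(\rho P\,\Eb U_t-Y\bigr)\qquad\text{for all }t\ge0 .
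\end{equation}

\subsection{An approximate solution}

For $q=2^i\La\le\fe^{-1}$ we define frequency blocks. We set $\Delta_\La=P$, and for $i\ge1$ we let $\Delta_q$ project on $q/2<|k|_\infty\le q$, except that the last block has no upper limit. There are $O(\log\fe^{-1})$ blocks, and $\Omega\approx q$ on block $q$. We write $g=\CO_\alpha(a)$ if $\Delta_qg=\CO(a(q/\La)^{-\alpha})$ uniformly in $q$.

For a process $g$ which is stationary in $t$, let $Ig(t)=\int_0^\infty e^{-sA_\La}\fm\,g(t-s)\,ds$. On block $q$ the symbol $e^{-sA_\La}\fm$ is of type $e^{-csq^2}$. Hence
\begin{equation}\label{eq:Schauder}
I\,\CO_\alpha(a)=\CO_{\alpha+2}(a\La^{-2}).
\end{equation}
For $\alpha<0<\alpha'$ we have the usual paraproduct bounds
\begin{equation}\label{eq:product}
\begin{aligned}
\CO_\alpha(a)\,\CO_{\alpha'}(a')&=\CO_\alpha(aa')+\CO\bigl(aa'(\fe\La)^{(\alpha+\alpha')\wedge0}\bigr),\\
\CO_{\alpha'}(a)\,\CO_{\alpha'}(a')&=\CO_{\alpha'}(aa').
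\end{aligned}
\end{equation}
To see the first, apply H\"older's inequality to each pair of blocks $q,q'$. If $q\ge8q'$, their product lies in blocks comparable to $q$, which gives the first term. Otherwise it is $\CO(aa'(q'/\La)^{-\alpha-\alpha'})$, which gives the second. The other bound holds because a product of two blocks only meets blocks of order at most $q\vee q'$.

Let $\mathsf u=y+Z$. For any field write $g_j=T_jg$. Let $s_j^\La$ be the variance of $Z_j$, and let $\wick{\mathsf u_j^n}=H_n(\mathsf u_j;s_j^\La)$. Then
\begin{equation}\label{eq:Wick}
\wick{\mathsf u_j^n}=\CO_{-n/2}(\La^{n/2}),\qquad n=1,2,3 .
\end{equation}
Indeed, the spectral density of $Z_j$ is $O(\Omega^{-2})$ and has total mass $O(\fe^{-1})$. Its convolution square is therefore $O(\Omega^{-1})$, and its convolution cube is $O(\log\fe^{-1})$. Hence $\Delta_qH_n(Z_j;s_j^\La)$ has variance $O(q^n\log\fe^{-1})$; for the last block we use the total variance $O(\fe^{-n})$. Hypercontractivity gives the higher moments. Finally, expand $\wick{\mathsf u_j^n}$ in powers of $y_j$, which is $\CO(\La^{1/2})$ and has frequencies $O(\La)$.

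Replacing $s_j$ by $s_j^\La$ in (A3) changes $B$ into
\[
B_\La=B+3\sum_jc_j(s_j^\La-s_j)\tT_jT_j .
\]
With $t_*=\int_k(G_*-Q^{-1})=O(\La)$, we have $s_j^\La-s_j=t_*+O(\fe^2\La^3)$. So $B_\La$ has the same form as $B$, and \eqref{eq:mass} gives
\begin{equation}\label{eq:b}
B_\La(0)=b+\fs-\fq+O(\fe^2\La^3),\qquad b:=\mu-M+3t_*=O(\La).
\end{equation}
We now make two Picard iterations:
\begin{align*}
F_1&=\sum_jc_j\tT_j\wick{\mathsf u_j^3}+B_\La\mathsf u,&v&=-IF_1,\\
F_2&=3\sum_jc_j\tT_j\bigl(\wick{\mathsf u_j^2}\,v_j\bigr)+B_\La v+\fe^2V(\mathsf u),&w&=-IF_2 .
\end{align*}

\begin{lemma}\label{lem:mean}
One has $\Eb U_0=y-G\,\Eb(F_1+F_2)+\CO^{(2)}(\La^{-2}\fe^{1/18})$.
\end{lemma}

\begin{proof}
By \eqref{eq:Wick} and \eqref{eq:Schauder}, $F_1=\CO_{-3/2}(\La^{3/2})$ and $v=\CO_{1/2}(\La^{-1/2})$. By \eqref{eq:product},
\[
\wick{\mathsf u_j^2}\,v_j=\CO_{-1}(\La^{1/2})+\CO(\fe^{-1/2}).
\]
Since $\mathsf u_j=\CO(\fe^{-1/2})$, we also have $\fe^2V(\mathsf u)=\CO(\fe^{-1/2})$. Hence $F_2=\CO_{-1}(\fe^{-1/2})$ and $w=\CO_1(\fe^{-1/2}\La^{-2})$. In particular $z:=v+w=\CO_{1/2}(\La^{-1/2})$.

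The residual $r=\mathcal N(\mathsf u+z)-F_1-F_2$ equals
\[
\sum_jc_j\tT_j\bigl(3\,\wick{\mathsf u_j^2}\,w_j+3\mathsf u_jz_j^2+z_j^3\bigr)+B_\La w+\fe^2\bigl(V(\mathsf u+z)-V(\mathsf u)\bigr)+R(\mathsf u+z).
\]
By \eqref{eq:product}, the two terms containing $w$ explicitly are $\CO_{-1}(\fe^{-1/2}\La^{-1})$, and $\mathsf u_jz_j^2=\CO_{-1/2}(\La^{-1/2})$. By H\"older's inequality, $z_j^3$ and the term with $V$ are $\CO(\La^{-1/2})$. The last term is $\CO(\fe^{1/2})$ by (A3). Thus $r=\CO_{-1}(\fe^{1/18})$, and $\Omega^{-1}r=\CO^{(2)}(\La^{-1}\fe^{1/18})$.

The difference $\zeta=U-\mathsf u-z$ solves
\[
\partial_t\zeta=-\fm\bigl(\nabla S_Y(U)-\nabla S_Y(\mathsf u+z)+r\bigr).
\]
The convexity bound in \eqref{eq:SY} and $\fm\le1$ give
\[
\frac d{dt}\langle\zeta,\fm^{-1}\zeta\rangle\le-c\La^2\langle\zeta,\fm^{-1}\zeta\rangle+C\|\Omega^{-1}r\|_{L^2}^2 .
\]
Taking expectations, we get $\limsup_{t\to\infty}\|\zeta_t\|_2\lesssim\La^{-1}\|\Omega^{-1}r\|_2$. This proves the lemma, because $\Eb\zeta_t=\Eb U_0-y+G\,\Eb(F_1+F_2)$ does not depend on $t$.
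\end{proof}

\subsection{Proof of Proposition~\ref{prop:score}}

It remains to compute $\Eb F_1$ and $\Eb F_2$. Let $f_*=y_*^3+by_*$. We have
\[
\Eb F_1=\sum_jc_j\tT_jy_j^3+B_\La y .
\]
On frequencies $O(\La)$ one has $T_0=1$ and, in the case \eqref{eq:T}, $T_\pm=1\mp i\fe k_0$, up to symbols of type $\fe^2\La^2$. The terms of first order in $\fe k_0$ cancel between $j=+$ and $j=-$. Together with \eqref{eq:b} and the bound on $\rho-1$, this gives
\begin{equation}\label{eq:F1}
\Eb F_1=f_*+(\fs-\fq)y_*+\CO(\fe^2\La^{7/2}).
\end{equation}

Write $\Gamma^{(n)}_{jl}=\Gamma^{(n)}_{jl}[A_\La]$ and $\lambda_j=\frac12\int_k|T_j|^2B_\La G^2$. Wick's theorem yields
\begin{equation}\label{eq:F2}
\begin{aligned}
\Eb F_2={}&-3\sum_jc_j\tT_j\bigl(y_j^2\,T_jG\,\Eb F_1+2\lambda_jy_j\bigr)-B_\La G\,\Eb F_1\\
&-18\sum_{j,l}c_jc_l\tT_j\bigl(y_j\,\Gamma^{(1)}_{jl}y_l^2+\Gamma^{(2)}_{jl}y_l\bigr)+\fe^2\,\Eb V(\mathsf u).
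\end{aligned}
\end{equation}

The terms in the first line are $\CO(\La^{1/2})$ and have frequencies $O(\La)$. In them we replace $T_j,\tT_j,G,y,B_\La$ by $1,1,G_*,y_*,b$. By (A1) and \eqref{eq:b}, we also have $2\lambda_j=b\int_kG_*^2+\CO(\fe\La+\La^{-1})$, where the sum runs over all of $\frac{2\pi}L\Z^3$. The total error is $\CO(\fe\La^{3/2}+\La^{-1/2})$.

By Lemma~\ref{lem:loops}, the double sum in the second line equals
\[
-18\,y_*\Gamma^{(1)}_*y_*^2-18\,\Gamma^{(2)}_*y_*-\fs y_*+\CO^{(2)}(\fe\La^{3/2}),
\]
where $\Gamma_*^{(1)}$ and $\Gamma_*^{(2)}$ depend only on $M$, $L$ and $\fe$.

Finally we expand $\fe^2\,\Eb V(y+Z)$ in powers of $y$. The terms of even degree vanish, and those of degree three and five are $\CO(\fe\La^{3/2})$. Consider the linear term. The $T_j$ are convolutions in $x_0$ with probability measures of first moment $O(\fe)$, and a shift by $s$ changes $y$ by $\CO(|s|\La^{3/2})$. So this term is $\fe^2\,\E[DV(Z)1]\,y+\CO(\fe\La^{3/2})$. In law, $Z^\circ$ is the sum of $Z$ and an independent centred Gaussian field of variance $O(\La)$. Expanding in the latter gives $\fe^2\,\E[DV(Z)1]=\fq+O(\fe\La)$. Hence
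\[
\fe^2\,\Eb V(\mathsf u)=\fq y_*+\CO(\fe\La^{3/2}).
\]

When we add \eqref{eq:F1} and \eqref{eq:F2}, the model-dependent constants $\fs$ and $\fq$ cancel. By \eqref{eq:exponents}, $\Eb(F_1+F_2)=\mathcal F+\CO^{(2)}(\fe^{1/18})$, where
\[
\mathcal F=f_*-(3y_*^2+b)\,G_*f_*-3b\Bigl(\int_kG_*^2\Bigr)y_*-18\,y_*\Gamma^{(1)}_*y_*^2-18\,\Gamma^{(2)}_*y_* .
\]
We insert this and Lemma~\ref{lem:mean} in \eqref{eq:Tweedie}. Note that $\rho PG=\rho^{-1}PG_*$ and $\La^2PG_*\le1$. As $\mathcal F=\CO^{(2)}(\La^{3/2})$, dropping the factor $\rho^{-1}$ costs $\CO^{(2)}(\fe^2\La^{7/2})$. The proposition follows, with
\[
\mathbf s_{M,\mu}(Y)=\La^2\bigl(y_*-Y-PG_*\mathcal F\bigr).\tag*{$\square$}
\]

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Throughout this section we assume \eqref{eq:chi}. The action $S$ is either $S_\fc$ or a lattice action, and $u$ has density $e^{-S}$. We set $X=X_\ga$ in the first case and $X=u$ in the second.

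\begin{lemma}\label{lem:moments}
For every $p\in[2,\infty)$ one has $\|Pu\|_p\lesssim\|Pu\|_2+1$.
\end{lemma}

\begin{proof}
By \eqref{eq:u-given-X} and $\fe^2\La^3\le1$, it suffices to show $\|PX\|_p\lesssim\|PX\|_2$. Take a Schwartz function $\psi_0\ge0$ whose Fourier transform is supported in $[-1,1]^3$ and positive in the interior. Let $\psi=\psi_0*(1+|\cdot|^2)^{-5}$ and $\psi_\lambda=\lambda^3\psi(\lambda\,\cdot)$. Then $\psi(x)\approx(1+|x|)^{-10}$, so $\psi_{2\La}\lesssim\psi_\La$. Moreover, $1/\widehat\psi_{2\La}$ is of type $1$ on $|k|_\infty\le\La$, and $\widehat\psi_\La$ is supported there. Using \eqref{eq:Newman} and then the positivity of correlations, we get
\[
\|PX\|_p\lesssim\|\psi_{2\La}*X\|_p\lesssim\|\psi_{2\La}*X\|_2\lesssim\|\psi_\La*X\|_2\lesssim\|PX\|_2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:compare}
Let $S'$ be a lattice action with the same parameter $M$ as $S$, and with $|\mu(S')-\mu(S)|\lesssim\fe\La$. Suppose that its field $\varphi$ has the law $\nu^{a,L}_{\mu'}$ with $\mu'\ge\mu$. There is a constant $K_0$ such that, for every $K$ and all sufficiently small $\fe$, the bound $\|Pu\|_2^2\le K\La$ implies
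\[
\|Pu\|_2^2\le K_0\La\qquad\text{and}\qquad d_f(X,\varphi)\lesssim\fe^{1/19}.
\]
\end{proposition}

\begin{proof}
Let $Y$ and $Y'$ be the observations \eqref{eq:observation} for $S$ and $S'$. By Lemma~\ref{lem:moments}, $Y=\CO(\La^{1/2})$. We apply Proposition~\ref{prop:score} to both actions, with this same $Y$. It shows that the Fisher information of $Y$ relative to $Y'$ satisfies
\[
\mathcal I:=\E\|\nabla\log p_S(Y)-\nabla\log p_{S'}(Y)\|_{L^2}^2\lesssim L^3\fe^{2/19}.
\]
The vector $Y'$ is a uniformly Lipschitz function of $\varphi$ and an independent standard Gaussian. By Theorem~\ref{thm:LSI}, its law satisfies a logarithmic Sobolev inequality with a uniform constant. By \cite{OV00}, the squared $2$-Wasserstein distance between $Y$ and $Y'$ is then $O(\mathcal I)$. So there is a coupling with
\begin{equation}\label{eq:coupling}
\|Y-Y'\|_2\lesssim\fe^{1/19}.
\end{equation}
Theorem~\ref{thm:LSI} also gives $\|Y'\|_2^2\lesssim\La$. For small $\fe$ we obtain $\|Pu\|_2\le2\|Y\|_2\le2\|Y'\|_2+1$. This is the first claim, with $K_0$ independent of $K$.

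For the second claim we translate all test functions by one independent uniform point $x$ of the continuous torus. The law of $X$ is invariant under the translations of $\T$. So this changes the law of $(\langle X,f_i\rangle)_i$ by at most a constant times the mesh times $\|X\|_2$. That is $O(\fe^{1/2})$, because $\|X_\ga\|_2=\delta^{-1}$ and $\|u\|_2\lesssim\fe^{-1/2}$ in the lattice case.

After this translation, second moments are computed by Plancherel's identity. The frequencies $|k|_\infty>\La$ of $X$ contribute less than any power of $\fe$, since $\widehat f_i$ decays rapidly. By \eqref{eq:u-given-X} and \eqref{eq:observation}, $Y-PX$ is the sum of a Gaussian field with covariance $O(\La^{-2})$ and the image of $PX$ under a multiplier bounded by $C(\fe+\fe^2|k|^2)$. Hence $\langle Y-X,f_i(\cdot-x)\rangle$ has $L^2$ norm $O(\La^{-1}+\fe\La^{1/2})$. The same statements hold for $Y'$ and $\varphi$. Finally, $\langle Y-Y',f_i(\cdot-x)\rangle$ has $L^2$ norm at most $\|f_i\|_{L^1}\|Y-Y'\|_2$, and \eqref{eq:coupling} completes the proof.
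\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statements about $h_{\ga,L}$ were proved in Section~\ref{sec:constant}.

Let $\varphi^a$ have the law $\nu_\mu^{a,L}$. Apply Proposition~\ref{prop:compare} to the meshes $a$ and $a/2$, with $\fe=a$ and $M=1$. Its hypothesis holds by Theorem~\ref{thm:LSI}. Summing over dyadic meshes, we get
\begin{equation}\label{eq:lattice-rate}
d_f(\varphi^a,\Phi_{\mu,L})\lesssim a^{1/19}.
\end{equation}

We return to the scaling \eqref{eq:scaling} and fix the mesh $a=2^{-m}L\in(\fe/2,\fe]$. The field $h$ in the theorem corresponds to $\fc_1=\fc_L-\mu+O(\ga)$, and $\ga\lesssim\fe\La$. We obtain the a priori bound at $\fc_1$ by continuity in $\fc\in[-1,\fc_1]$. For such $\fc$ let
\[
M=\max(1,d-\fc-\La),
\]
so that Lemma~\ref{lem:admissible} applies. We choose a lattice action $S'$ with the same $M$ as follows.
\begin{itemize}
\item If $M>1$, then \eqref{eq:mass-Kac} gives $\mu(S_\fc)=M+\La+O(\sqrt M+\log\fe^{-1})\ge\La/2$. We take $\mu(S')=\mu(S_\fc)$. Then $\mu'\ge\mu$ by \eqref{eq:lattice-mass}.
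\item If $M=1$, we take $\mu'=\mu(S')=\mu+\fc_1-\fc$. Then $|\mu(S')-\mu(S_\fc)|\lesssim\fe\La$ by \eqref{eq:mass-linear}.
\end{itemize}
Thus Proposition~\ref{prop:compare} applies for every $\fc\in[-1,\fc_1]$, with uniform constants.

At $\fc=-1$, the bound \eqref{eq:Hess} and the Brascamp--Lieb inequality show that the covariance of $u$ is at most $C(1+|k|_\fe^2)^{-1}$. This remains true after adding a linear term to the action. A shift of $u$ by a constant of size $O(\ga^8)$ turns $\eta$ into a linear term with coefficient $O(\ga^4)$, so the mean of $u$ is $O(1)$. Hence $\|Pu\|_2^2\le K_0\La$ at $\fc=-1$, after increasing $K_0$ if necessary.

The function $\fc\mapsto\|Pu\|_2^2$ is continuous. By Proposition~\ref{prop:compare} with $K=2K_0$, it takes no value in $(K_0\La,2K_0\La]$ when $\ga$ is small. It is therefore at most $K_0\La$ at $\fc=\fc_1$, where $M=1$ and $\mu'=\mu$. The same proposition gives
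\begin{equation}\label{eq:final}
d_f(X_\ga,\varphi^a)\lesssim\fe^{1/19}\lesssim\ga^{1/10}.
\end{equation}
We let $n\to\infty$ and combine this with \eqref{eq:lattice-rate}.
\end{proof}

\subsection{Ground states and the critical field}

\begin{proof}[Proof of Corollary~\ref{cor:ground}]
For fixed $\ga$ and all large $L\in2^{\mathbb N}$ we have $|h_\ga-h_{\ga,L}|\le\ga^5$ and $|\delta_L|\le\fe\La$. So \eqref{eq:final} holds with a constant independent of $L$. By Proposition~\ref{prop:compare}, we may replace the law $\nu_\mu^{a,L}$ there by $\nu^{a,L}_{\mu+\delta_L}$. Let $L\to\infty$ and then $\ga\to0$, and use the convergence from \cite{PW26} recalled in Section~\ref{sec:phi4}. This gives convergence in law. The second moments are bounded, by \eqref{eq:final} and Theorem~\ref{thm:LSI}. Positivity of correlations and \eqref{eq:Newman}, applied with test functions dominating the $|f_i|$, then bound all moments. Hence the moments converge.
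\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:critical}]
Let $\mu>\mu_c$ and $h=h_\ga+\mu\ga^4$. Apply Theorem~\ref{thm:main} with $\eta=\ga^{10}$ and one test function of integral one. Since $\Phi_{\mu,L}$ is centred, the magnetisation per site is $O(\delta\ga^{1/10})$ uniformly over large $L\in2^{\mathbb N}$. The free energy per site is concave in $\eta$ and converges to the ground state energy per site. Hence
\begin{equation}\label{eq:small-m}
m_\ga(h)\lesssim\ga^{2+1/10}.
\end{equation}

Suppose that $m_\ga(h')>0$ for some $h'>h$. We follow the argument of \cite{ABF87}. Let $\mathsf M(s,\eta)$ be the magnetisation per site of \eqref{eq:H}, at finite $N$ and $\beta$, with interaction $e^sK_\ga$ and transverse field $e^{-2s}h'$. It is non-decreasing in $s$ and in $\eta>0$. The differential inequality of \cite[Thm.~B]{CI10}, divided by $\mathsf M$, reads
\[
1\le\eta\,\partial_\eta\log\mathsf M+\mathsf M^2+\tfrac12\partial_s\mathsf M^2 .
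\]
Let $s_0=\frac13\log(h'/h)$. Integrating over $s\in[0,s_0]$ and averaging over $\log\eta\in[\log\eta_1,\log\eta_2]$ gives
\[
s_0\le s_0\,\frac{|\log\mathsf M(0,\eta_1)|}{\log(\eta_2/\eta_1)}+\Bigl(s_0+\frac12\Bigr)\mathsf M(s_0,\eta_2)^2 .
\]
At $s=s_0$ the Hamiltonian is a multiple of \eqref{eq:H} with transverse field $h$. Let $N,\beta\to\infty$, then $\eta_1\to0$, then $\eta_2\to0$. The first term on the right vanishes because $m_\ga(h')>0$. We are left with $m_\ga(h)^2\ge s_0/(s_0+\frac12)$. By \eqref{eq:small-m}, $h'-h\lesssim\ga^{4+1/5}$. Since $\mu>\mu_c$ was arbitrary, the corollary follows.
\end{proof}

\appendix
\section{Properties of the kernels}\label{sec:kernels}

The first lemma concerns the Ising-Kac model. It is the analogue of the Fourier estimates on Kac kernels in \cite{MW17,GMW23}.

\begin{lemma}\label{lem:kernel}
One has $0\le\fm\le1$, $\int_kT_0\fm\lesssim\fe^{-3}$ and $1-\fm T_0\gtrsim\fe^2|k|_\fe^2$. The symbols $\fm-1$ and $T_0-1$ are of type $\fe^2|k|_\fe^2$. For $|k|\le\fe^{-1}$, the symbol $\fe^{-2}(1-\fm T_0)-|k|^2$ is of type $(\fe+\fe^2|k|^2)|k|^2$.
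\end{lemma}

\begin{proof}
Write $\bar k=(k_1,k_2)$. By Poisson summation, $\widehat K(k)$ is proportional to $\sum_{z\in\Z^2}\widehat\fK((\eps\bar k+2\pi z)/\ga)$, so it is non-negative. On the Brillouin zone it differs from $\widehat\fK(\eps\bar k/\ga)$, together with its derivatives, by less than any power of $\ga$. This difference is even and vanishes at the origin. The function $\widehat\fK$ is Schwartz, and it satisfies $\widehat\fK(p)=1-|p|^2+O(|p|^4)$ and $1-\widehat\fK(p)\gtrsim|p|^2\wedge1$. The claims now follow from $\eps/\ga=\fe(1+O(\ga^3))$, $T_0=(1+\fe^2k_0^2)^{-1}$ and $n\ge\fe^{-2}$.
\end{proof}

We next compare the loop sums \eqref{eq:Gamma} with their continuum versions, in which $\fm=T_j=\tT_j=1$ and the $q_i$ run over all of $\frac{2\pi}L\Z^3$. Let $\Gamma^{(1)}_*$ be the continuum version of $\Gamma^{(1)}[A_*]$. Let $\Gamma^{(2)}_*(k)$ be the continuum version of $\Gamma^{(2)}[A_*](k)-\Gamma^{(2)}[Q](0)$, with the difference taken inside the sum.

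\begin{lemma}\label{lem:loops}
Let $S$ be admissible.
\begin{enumerate}
\item On functions with frequencies $|k|_\infty\le2\La$, the operator $\Gamma^{(1)}_*$ has $L^p$ norm $O(\La^{-1})$, and $\Gamma^{(1)}_{jl}[A_\La]-\Gamma^{(1)}_*$ has $L^p$ norm $O(\fe\log\fe^{-1})$, for $1<p<\infty$.
\item For $|k|_\infty\le\La$, the numbers $\Gamma^{(2)}_{jl}[A](0)$ and $\Gamma^{(2)}_*(k)$ are $O(\log\fe^{-1})$, and
\[
\Gamma^{(2)}_{jl}[A_\La](k)=\Gamma^{(2)}_{jl}[A](0)+\Gamma^{(2)}_*(k)+O(\fe\La\log^2\fe^{-1}).
\]
\item If $M=1$, then $\fs=\frac3{8\pi^2}\log\fe^{-1}+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For fixed $q=q_1$, the summand is a translate of a multiplier in the variable $p$, and translation does not change the norm of a multiplier. In the continuum this norm is $O((|q|+\La)^{-4})$, which gives the first bound. For $|q|\le\fe^{-1}/10$, (A1) shows that the difference of the two summands has norm $O(\fe(|q|+\La)^{-3})$. These norms sum to $O(\fe\log\fe^{-1})$. The remaining $q$ contribute $O(\fe)$ to either sum, because $\int_qT_0\fm\lesssim\fe^{-3}$.

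(2) Let $\Psi$ and $\Psi^\circ$ be the summands of $\Gamma^{(2)}_{jl}[A_\La](k)$ and $\Gamma^{(2)}_{jl}[A](0)$. Let $\Psi_*$ and $\Psi_*^\circ$ be the corresponding continuum summands. Set
\[
r=1+|q_1|_\fe\vee|q_2|_\fe,\qquad r_0=1+\min\bigl(|q_1|_\fe,|q_2|_\fe,|q_1+q_2|_\fe\bigr).
\]
By (A1), $\Psi$ and $\Psi^\circ$ are bounded by a constant times
\[
\mathcal W=r^{-2}\prod_{i=1,2}\frac{(T_0\fm)(q_i)}{1+|q_i|_\fe^2}.
\]
Each factor in the product has sum $O(\lambda)$ over $|q_i|_\fe\le\lambda$, for $\lambda\ge1$. It follows that $\int_{q_1}\int_{q_2}\mathcal W$, restricted to given dyadic sizes of $r$ and $r_0$, is $O(r_0/r)$. When the minimum defining $r_0$ is attained at $q_1+q_2$ and $r_0\ll r$, it is even $O(r_0^3/r^3)$. In particular $\Gamma^{(2)}_{jl}[A](0)=O(\log\fe^{-1})$.

If $r_0\ge10\La$, then $A_\La=A$ at all the frequencies involved. So $\Psi$ and $\Psi^\circ$ differ only by the shift of $p$ by $k$, and their gradient in $p$ is $O(\mathcal W/r_0)$. In all cases, therefore,
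\[
|\Psi-\Psi^\circ|\lesssim\mathcal W\,(1\wedge\La/r_0).
\]
The same holds in the continuum, with $|q|$ in place of $|q|_\fe$. Hence the sum defining $\Gamma^{(2)}_*(k)$ converges absolutely and is $O(\log\fe^{-1})$. Also, the region $r>\fe^{-1}/10$ contributes $O(\fe\La\log\fe^{-1})$ to the sum of $\Psi-\Psi^\circ$ and to that of $\Psi_*-\Psi_*^\circ$.

For $r\le\fe^{-1}/10$, (A1) shows that $\Psi-\Psi_*$ and $\Psi^\circ-\Psi^\circ_*$ obey the same size and gradient bounds, with an additional factor $\fe(r+\La)$. Thus
\[
|\Psi-\Psi^\circ-\Psi_*+\Psi^\circ_*|\lesssim\mathcal W\,(1\wedge\La/r_0)\,\fe(r+\La).
\]
Each pair of dyadic sizes contributes $O(\fe\La)$, which proves (2).

(3) The same bounds show that $\Gamma^{(2)}_{jl}[A](0)$ is within $O(1)$ of the sum of $\Psi_*^\circ$ over $r\le\fe^{-1}/10$. This sum does not depend on the action. So $\fs$ is within $O(1)$ of its lattice value $6\int C_1^3=\frac3{8\pi^2}\log\fe^{-1}+O(1)$.
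\end{proof}

\end{document}
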